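\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Homogenization for the Viscous G-equation]{Homogenization for the Viscous G-equation\\ in Random Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure homogenization for the viscous G-equation in bounded incompressible flows that are steady or time-periodic, spatially stationary ergodic, and have mean smaller than the laminar flame speed. The proof rests on a spreading estimate that is uniform over all incompressible flows of a given amplitude. We also show that homogenization can fail, with or without viscosity, when periodicity in time is weakened to stationarity.
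\end{abstract}

\maketitle

\section{Introduction and Main Results}

A premixed flame carried by a turbulent gas is commonly described by the G-equation
\begin{equation}\label{G}
u_t+V(t,x,\omega)\cdot\nabla u=\nu\Delta u+c(t,x,\omega)|\nabla u|
\end{equation}
on $(0,\infty)\times\R^d$, where $d\ge2$ and $\omega$ belongs to a probability space $(\Omega,\mathcal F,\bbP)$. The burnt region, in which $u$ is large, is transported by the flow $V$ and expands with the laminar speed $c$. When $\nu>0$, which we assume unless we say otherwise, \eqref{G} is the \emph{viscous G-equation}. Its Laplacian is a simplified model for the effect of curvature on the flame speed (see \cite{LXY1,LXY2,XYR}). We will work with the following media.

\begin{definition}
Let $M\ge1$. A measurable pair $(V,c):\R\times\R^d\times\Omega\to\R^d\times\R$ is an \emph{incompressible medium with bound $M$} if $|V|\le M$, $1\le c\le M$, and ${\rm div}\,V(t,\cdot,\omega)=0$ in the sense of distributions for all $(t,\omega)$. It is \emph{time-periodic} if it has period $1$ in $t$. It is \emph{spatially stationary ergodic} if there is a measurable, measure-preserving, ergodic action $\{\Upsilon_y\}_{y\in\R^d}$ on $\Omega$ such that
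\[
(V,c)(t,x,\Upsilon_y\omega)=(V,c)(t,x+y,\omega).
\]
A medium with both properties has the \emph{mean flow} $\bar V:=\bbE\int_0^1V(t,0,\cdot)\,dt$.
\end{definition}

The period and the lower bound on $c$ are only normalizations, and steady media count as time-periodic. The large scale behavior of flames is governed by the rescaled equation
\begin{equation}\label{Ge}
u^\eps_t+V(\eps^{-1}t,\eps^{-1}x,\omega)\cdot\nabla u^\eps=\eps\nu\Delta u^\eps+c(\eps^{-1}t,\eps^{-1}x,\omega)|\nabla u^\eps|.
\end{equation}
The question is whether its solutions have a deterministic limit as $\eps\to0$, and in particular whether a turbulent flame speed exists. The case of interest is that of strong flows, for which the Hamiltonian is not coercive. As far as we know, the question has been open for $\nu>0$ and general stationary ergodic flows, even steady ones in the plane.

We answer it by following the strategy that Zlato\v s \cite{Zla} used for KPP reactions. There the leading order of any solution is recovered from solutions with localized data (the \emph{virtual linearity} of \cite{ZlaVL}). Periodicity in time makes the travel times of the latter subadditive, and the resulting Wulff shape determines the whole homogenized dynamic. Both steps use the hair-trigger effect, by which the reaction restores whatever height a solution loses to diffusion.

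No such mechanism is present in \eqref{G}, where the maximum of a solution can only decrease. One could therefore expect a strong flow with structure on many scales to dilute any localized solution until nothing is left of it. Our first result shows that incompressibility rules this out. It is deterministic, and it will be our substitute for the hair-trigger effect. Below, $B_r(y)$ is an open ball, $B_r:=B_r(0)$, and $|E|$ is the Lebesgue measure of $E$.

\begin{theorem}\label{T1}
There is $\kappa_d>0$ depending only on $d$, and there are $R_0,\beta>0$ depending only on $(d,M,\nu)$, such that the following holds for any incompressible medium with bound $M$ and any $\omega$. If $R\ge R_0$ and $u$ solves \eqref{G} with $u(0,\cdot)=\chi_{B_R}$, then for all $t>0$,
\[
\Big|\Big\{x\in\R^d\,\Big|\, u(t,x)\ge1-e^{-\beta(\ln R)^{1/3}}\Big\}\Big|\ge\kappa_d\,t^d .
\]
\end{theorem}

{\it Remark.} For $\nu=0$ such a bound follows from the isoperimetric inequality, because each level set then evolves on its own. This observation underlies the inviscid theory \cite{CNS,CS,BIN}. For $\nu>0$ and increasing convex $F$ with $F(0)=0$ we have
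\[
\frac d{dt}\int F(u)\,dx=\int c\,|\nabla F(u)|\,dx-\nu\int F''(u)|\nabla u|^2\,dx,
\]
and the last term, which mixes the levels, has the wrong sign. We will avoid it by building $F$ from many slightly convex maps, each applied after averaging on a new spatial scale.
\smallskip

Our main result is the following.

\begin{theorem}\label{T2}
Let $\nu>0$, and let $(V,c)$ be a time-periodic spatially stationary ergodic incompressible medium with $|\bar V|<1$. Then there is a deterministic bounded open convex set $\calS\supseteq B_1(\bar V)$ such that the following hold for almost all $\omega\in\Omega$.

\noindent{\rm(i)} If $u_0$ is bounded and uniformly continuous, and $u^\eps$ solves \eqref{Ge} with $u^\eps(0,\cdot)=u_0$, then locally uniformly on $[0,\infty)\times\R^d$,
\[
\lim_{\eps\to0}u^\eps(t,x)=\bar u(t,x):=\sup_{v\in\calS}u_0(x-tv).
\]

\noindent{\rm(ii)} If $G\subseteq\R^d$ is open and $u^\eps(0,\cdot)=\chi_G$, then $u^\eps$ converges to the characteristic function of $G^\calS:=\{(t,x)\in[0,\infty)\times\R^d\,|\,x\in G+t\calS\}$, locally uniformly away from the boundary of this set in $[0,\infty)\times\R^d$.

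\noindent{\rm(iii)} If $u$ solves \eqref{G} with $u(0,x)=-q\cdot x$ for some $q\in\R^d$, then for each $\Lambda\ge1$,
\[
\lim_{T\to\infty}\ \sup_{0\le t\le\Lambda T,\ |x|\le\Lambda T}\frac{|u(t,x)+q\cdot x-H(q)t|}T=0,
\qquad\text{where}\quad H(q):=\sup_{v\in\calS}q\cdot v .
\]
\end{theorem}

{\it Remark.} So $\calS$ is the Wulff shape for \eqref{G}, the turbulent flame speed in a unit direction $e$ is $H(e)$, and $\bar u$ is the viscosity solution to $\bar u_t=H(-\nabla\bar u)$. The flow may have any amplitude and need not be mixing or continuous, and nothing is assumed about its stream function.
\smallskip

The closest earlier result is due to Cardaliaguet and Souganidis \cite{CS}, who proved homogenization for the \emph{inviscid} equation in steady stationary ergodic incompressible flows with small mean. It was preceded by the periodic results \cite{XY,CNS} and the two-dimensional result \cite{NN}, and a quantitative version for flows with finite range of dependence is in \cite{Coo}. These works study reachable sets of a deterministic control system, a tool that is lost when $\nu>0$. The viscous equation was treated in periodic flows by Liu, Xin, and Yu \cite{LXY1,LXY2}. Viscous Hamilton--Jacobi equations with convex Hamiltonians in random media were homogenized in \cite{KRV,LS,AS,AT}, and in \cite{KV,JST} for time-dependent media, under coercivity hypotheses that \eqref{G} does not satisfy. For quasiconvex Hamiltonians, viscosity can even destroy stochastic homogenization \cite{Jin}.

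For time-dependent random flows and $\nu=0$, homogenization was obtained by Burago, Ivanov, and Novikov \cite{BIN} under finite range of dependence in time, and by Zhang and Zlato\v s \cite{ZZ} under decay of temporal correlations. Feldman \cite{Fel} proved that coercivity is recovered after a finite waiting time in space-time stationary ergodic incompressible flows with small mean, but homogenization in that generality appears to have remained undecided. Our last result shows that it is false. In particular, periodicity in time cannot be replaced by stationarity in Theorem \ref{T2}.

\begin{theorem}\label{T3}
There is $C>0$ such that for each small enough $a>0$ there is a smooth divergence-free random flow $V$, stationary and ergodic with respect to shifts in $(t,x)$, with $\bbE V=0$, $\|V\|_{C^1}\le Ca$, and the following property. Let $\nu\ge0$ and $c\equiv1$. Let $u^\eps$ solve \eqref{Ge} with $u^\eps(0,x)=u_0(x_1)$, where $u_0:\R\to[0,1]$ is continuous, equals $1$ on $(-\infty,0]$, and vanishes on $[\frac a4,\infty)$. Then there are deterministic $\eps_k\to0$ such that almost surely
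\[
\lim_{k\to\infty}u^{\eps_{2k}}\big(1,(1+\tfrac a2)e_1\big)=0
\qquad\text{and}\qquad
\lim_{k\to\infty}u^{\eps_{2k+1}}\big(1,(1+\tfrac a2)e_1\big)=1 .
\]
\end{theorem}

{\it Remark.} The construction adapts Ziliotto's idea \cite{Zil} of rare structures of two types that dominate on alternating scales.
\smallskip

Besides \cite{Zla}, we borrow from \cite{CS} the use of the subadditive theorem along a random subsequence. The passage from travel times to linear initial data follows Armstrong and Souganidis \cite{AS,AS2}. The commutator in Lemma \ref{L1} is of the type introduced in \cite{DL}, and the idea that such commutators are small where gradients are aligned is familiar from the theory of transport by BV fields \cite{Amb}.

\section{Proof of Theorem \ref{T1}}

We begin with standard facts that will be used throughout, and usually drop $\omega$ from the notation. For Borel $f$ of at most exponential growth, the Duhamel formula and the contraction principle yield a unique solution to \eqref{G} of at most exponential growth that equals $f$ at time $s$. We denote its value at time $t$ by $P_{s,t}f$. For $t>s$ it is continuous and measurable in $\omega$, and $u_t,D^2u\in L^p_{\rm loc}$ for all $p<\infty$.

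Each solution, and each difference of two solutions, satisfies a linear equation $v_t=\nu\Delta v+b\cdot\nabla v$ with $|b|\le2M$. So the comparison principle, the parabolic Harnack inequality, and Gaussian bounds are available \cite{Aro}. In particular, $P_{s,t}$ is continuous under pointwise convergence with a common exponential bound. Solutions with exponentially decaying data decay exponentially in $x$, as do the local $L^p$ norms of their derivatives, which justifies our integrations by parts. For such solutions, incompressibility gives
\begin{equation}\label{mass}
\frac d{dt}\int u\,dx=\int c|\nabla u|\,dx\ge\int|\nabla u|\,dx .
\end{equation}

Let $Q_{s,t}f:=-P_{s,t}(-f)$. Both $P=P_{s,t}$ and $Q=Q_{s,t}$ preserve order and commute with addition of constants and with multiplication by nonnegative constants. A sum of supersolutions is a supersolution, so
\begin{equation}\label{sub}
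P(f+g)\le Pf+Pg\qquad\text{and}\qquad Qf+Qg\le Q(f+g)\le Qf+Pg .
\end{equation}
If $L_0:=2M+\nu$, then $\sum_{i,\pm}e^{\pm(y_i-x_i)+L_0(t-s)}$ is a supersolution in the variables $(t,y)$. This gives $P_{s,t}[e^{|\cdot-x|/\sqrt d}](x)\le2d\,e^{L_0(t-s)}$. Therefore
\begin{equation}\label{fs}
P_{s,t}\chi_E(x)\le2d\,e^{L_0(t-s)-\dist(x,E)/\sqrt d}
\end{equation}
for Borel sets $E$, and there is $L\ge\sqrt d\,(L_0+1)$, depending only on $(d,M,\nu)$, such that
\begin{equation}\label{tail}
P_{s,t}\big[\,|\cdot-x|\,\chi_{\{|\cdot-x|\ge L(t-s)\}}\big](x)\le e^{-2(t-s)}\qquad\text{when }t-s\ge1 .
\end{equation}

The next lemma is the place where incompressibility is used in a new way. For $p,q\in\R^d$, let $|p\wedge q|:=(|p|^2|q|^2-(p\cdot q)^2)^{1/2}$.

\begin{lemma}\label{L1}
Let $V\in L^\infty(\R^d;\R^d)$ be divergence-free, let $h\in C^1(\R^d)$ be bounded with bounded gradient, and let $f\in W^{1,1}(\R^d)$. Then for each $z\in\R^d$,
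\[
\Big|\int h(x)\,[V(x+z)-V(x)]\cdot\nabla f(x+z)\,dx\Big|\le\|V\|_\infty|z|\int|\nabla h(x)\wedge\nabla f(x+z)|\,dx .
\]
\end{lemma}

\begin{proof}
By approximation, we can assume that $V$ is smooth and $f\in C_c^\infty$. Let $F:=f(\cdot+z)$ and $V_s:=V(\cdot+sz)$. Integrating by parts twice, and using ${\rm div}\,V_s=0$ the second time, we get
\begin{align*}
\frac d{ds}\int h\,V_s\cdot\nabla F\,dx
&=-\int\big[(z\cdot\nabla h)(V_s\cdot\nabla F)+h\,V_s\cdot\nabla(z\cdot\nabla F)\big]dx\\
&=\int\big[(V_s\cdot\nabla h)(z\cdot\nabla F)-(z\cdot\nabla h)(V_s\cdot\nabla F)\big]dx .
\end{align*}
The last integrand is the inner product of the bivectors $V_s\wedge z$ and $\nabla h\wedge\nabla F$, so its absolute value is at most $|V_s||z||\nabla h\wedge\nabla F|$. It remains to integrate over $s\in[0,1]$.
\end{proof}

Fix an even function $0\le K\in C_c^\infty(B_1)$ with integral $1$, and let $C_0:=\max\{1,\|\nabla K\|_1\}$. Given an integer $N\ge1$, let
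\[
\alpha:=\frac1{48MC_0\sqrt N},\qquad\Phi(r):=r-\alpha r(1-r),\qquad\rho_k:=e^{2k\sqrt N},\qquad K_k:=\rho_k^{-d}K(\cdot/\rho_k).
\]
Then $\Phi$ maps $[0,1]$ onto itself, with $1-\alpha\le\Phi'\le1+\alpha$ and $\Phi''=2\alpha$ there. Note also that $\big(\frac{1+\alpha}{1-\alpha}\big)^N\le e^{3\alpha N}\le e^{\sqrt N}$. To any integrable $v:\R^d\to[0,1]$ we associate the functions
\begin{equation}\label{chain}
U_0:=v,\qquad W_k:=K_k*U_{k-1},\qquad U_k:=\Phi(W_k)\qquad(k=1,\dots,N).
\end{equation}

\begin{lemma}\label{L2}
There is $N_0=N_0(d,M,\nu)$ such that the following holds for all $N\ge N_0$. Let $v$ be a solution to \eqref{G} with values in $[0,1]$ and exponentially decaying initial data, and let $U_k(t,\cdot)$ be given by \eqref{chain} with $v(t,\cdot)$. Then for each $n\in\{1,\dots,N\}$ and almost all $t$,
\[
\frac d{dt}\int U_n\,dx\ge\frac12\int|\nabla U_n|\,dx .
\]
\end{lemma}

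\begin{proof}
Define weights by $g_n:=1$ and, for $k=n,\dots,1$,
\[
h_k:=g_k\Phi'(W_k),\qquad g_{k-1}:=K_k*h_k .
\]
All of them take values in $[(1-\alpha)^N,(1+\alpha)^N]$. Hence
\begin{equation}\label{grad}
|\nabla g_k|\le C_0e^{\sqrt N}\rho_{k+1}^{-1}\,g_k\qquad\text{and}\qquad|\nabla W_k|\le C_0\rho_k^{-1}.
\end{equation}
Let
\[
a_k:=\int g_k|\nabla U_k|\,dx\qquad\text{and}\qquad b_k:=\int g_k\,V\cdot\nabla U_k\,dx .
\]
Since $K$ is even, the chain rule gives $\frac d{dt}\int U_n\,dx=\int g_0v_t\,dx$. So \eqref{G} and \eqref{grad} yield
\begin{equation}\label{dE}
\frac d{dt}\int U_n\,dx\ge a_0-|b_0|-\nu\Big|\int\nabla g_0\cdot\nabla v\,dx\Big|\ge\big(1-\nu C_0e^{-\sqrt N}\big)a_0-|b_0| .
\end{equation}

Let us estimate $b_0$. Fix $k\in\{1,\dots,n\}$, let $\xi(x,z):=\nabla U_{k-1}(x+z)$, and let $e(x)$ be a unit vector with $\nabla W_k(x)=|\nabla W_k(x)|e(x)$. Consider the measure $d\mu:=h_k(x)K_k(z)\,dx\,dz$. Since $\int K_k(z)\xi(x,z)\,dz=\nabla W_k(x)$, we have
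\[
a_{k-1}=\int|\xi|\,d\mu,\qquad a_k=\int e\cdot\xi\,d\mu,\qquad b_{k-1}-b_k=\int[V(x+z)-V(x)]\cdot\xi\,d\mu .
\]
In particular, $a_0\ge a_1\ge\dots\ge a_n\ge0$. From $|e\wedge\xi|^2\le2|\xi|(|\xi|-e\cdot\xi)$ and the Cauchy--Schwarz inequality we also get
\begin{equation}\label{align}
\int|e\wedge\xi|\,d\mu\le\sqrt{2a_0(a_{k-1}-a_k)} .
\end{equation}
Next, $\nabla h_k=\Phi'(W_k)\nabla g_k+2\alpha g_k\nabla W_k$ and $g_k\le2h_k$. So \eqref{grad} shows that
\[
\rho_k|\nabla h_k\wedge\xi|\le C_0h_k\big(e^{-\sqrt N}|\xi|+4\alpha|e\wedge\xi|\big).
\]
We now apply Lemma \ref{L1} for each $z\in B_{\rho_k}$, integrate against $K_k$, and use \eqref{align}. This gives
\[
|b_{k-1}-b_k|\le MC_0e^{-\sqrt N}a_0+6\alpha MC_0\sqrt{a_0(a_{k-1}-a_k)} .
\]
We have $b_n=\int V\cdot\nabla U_n\,dx=0$ and $\sum_{k=1}^n(a_{k-1}-a_k)\le a_0$. Summing over $k$ and using the Cauchy--Schwarz inequality once more, we find that
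\[
|b_0|\le\big(MC_0Ne^{-\sqrt N}+6\alpha MC_0\sqrt N\big)a_0=\Big(MC_0Ne^{-\sqrt N}+\frac18\Big)a_0 .
\]
For large $N$, the right-hand side of \eqref{dE} is therefore at least $\frac12a_0\ge\frac12a_n=\frac12\int|\nabla U_n|\,dx$.
\end{proof}

We next compare these integrals with the measures of level sets of $v$. Let $N=2n$ and $\delta:=(1+\alpha)^{-n/2}$, and let $\Phi^k$ be the $k$-th iterate of $\Phi$. A direct computation gives
\[
\frac{\Phi(r)}{1-\Phi(r)}=\Big(1-\frac\alpha{1+\alpha r}\Big)\frac r{1-r}\le\frac1{1+\alpha}\cdot\frac r{1-r},
\]
so $\Phi^n(r)\le\delta r$ for $r\in[0,1-\delta]$. Since $\Phi$ is convex and increasing, Jensen's inequality shows inductively that $U_{k+j}\le K_{k+j}*\dots*K_{k+1}*\Phi^j(U_k)$. This also gives $\int U_k\,dx\le\int v\,dx$, and it follows that
\begin{equation}\label{upper}
\int U_{k+n}\,dx\le|\{U_k>1-\delta\}|+\delta\int v\,dx\qquad\text{for }k=0,n .
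\end{equation}
In the other direction, the numbers $d_k:=\|U_k-\Phi^k(v)\|_1$ satisfy $d_0=0$ and
\[
d_k\le(1+\alpha)d_{k-1}+(1+\alpha)^k\rho_k\|\nabla v\|_1 .
\]
Thus $d_N\le N(1+\alpha)^N\rho_N\|\nabla v\|_1$, and
\begin{equation}\label{lower}
\int U_N\,dx\ge|\{v=1\}|-e^{4N^{3/2}}\|\nabla v\|_1 .
\end{equation}

Let now $u$ be as in the theorem, with $R$ large depending on $(d,M,\nu)$. Put $\kappa:=2^{-d(d+6)}$, $T_0:=R/(8\sqrt d\,L_0)$, and $T_j:=2^jT_0$. By \eqref{mass} and \eqref{fs}, there is $C_1=C_1(d,M,\nu)$ such that
\begin{equation}\label{BV}
\int_0^t\!\!\int|\nabla u|\,dx\,ds\le\int u(t,x)\,dx\le C_1T^d\qquad\text{when }T\ge T_0\text{ and }t\le4T .
\end{equation}
Let $N_j$ be the largest even integer with $e^{4N_j^{3/2}}\le T_j^{1/2}$, and let $\delta_j$ be the corresponding $\delta$. Then $\delta_j\le\exp(-\beta_1(\ln T_j)^{1/3})$ for some $\beta_1=\beta_1(d,M)>0$. The essential point is that this is summable in $j$. So if
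\[
\lambda_0:=1-2d\,e^{-R/(4\sqrt d)}\qquad\text{and}\qquad\lambda_{j+1}:=(1-\delta_j)\lambda_j,
\]
then $\lambda_j\ge1-e^{-\beta(\ln R)^{1/3}}\ge\frac12$ for all $j$, with $\beta:=\beta_1/2$ and $R$ large. We will show that
\begin{equation}\label{ind}
|\{u(t,\cdot)\ge\lambda_j\}|\ge\kappa T_j^d\qquad\text{for all }t\in[T_j,2T_j].
\end{equation}
By \eqref{sub} and \eqref{fs} with $E=\R^d\setminus B_R$, we have $u\ge\lambda_0$ on $[0,2T_0]\times B_{R/2}$. So \eqref{ind} holds for $j=0$, even for all $t\in[0,2T_0]$. Once it is proved for all $j$, the theorem follows with $\kappa_d:=2^{-d}\kappa$.

Assume \eqref{ind} for some $j$, and write $T:=T_j$, $\delta:=\delta_j$, and $N=2n:=N_j$. By \eqref{BV}, there is $t_0\in[T,\frac32T]$ with $\|\nabla u(t_0,\cdot)\|_1\le2C_1T^{d-1}$. Let $v$ solve \eqref{G} for $t\ge t_0$ with
\[
v(t_0,\cdot)=\min\{\lambda_j^{-1}u(t_0,\cdot),1\}.
\]
Then $v\le\lambda_j^{-1}u$, so $\int v\,dx\le2C_1T^d$ for $t\in[t_0,4T]$. From \eqref{lower} and \eqref{ind} we obtain
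\[
\int U_N(t_0,x)\,dx\ge\kappa T^d-4C_1T^{d-1/2}\ge\frac\kappa2T^d,
\]
and Lemma \ref{L2} extends the last bound to all $t\ge t_0$. Hence \eqref{upper} with $k=n$ gives $|\{U_n(t,\cdot)>\frac12\}|\ge\frac\kappa4T^d$ for $t\in[t_0,4T]$. For these $t$, the Sobolev inequality yields
\[
\|\nabla U_n\|_1\ge\|U_n\|_{d/(d-1)}\ge\tfrac18\kappa^{1-1/d}T^{d-1}.
\]
Lemma \ref{L2}, now applied to $U_n$, shows that for $t\in[2T,4T]$,
\[
\int U_n(t,x)\,dx\ge\tfrac1{32}\kappa^{1-1/d}T^d=2^{d+1}\kappa T^d .
\]
Finally, \eqref{upper} with $k=0$ gives $|\{v(t,\cdot)>1-\delta\}|\ge\kappa(2T)^d$ for these $t$. Since $u\ge\lambda_jv$, this is \eqref{ind} for $j+1$, and the proof of Theorem \ref{T1} is complete.

\section{Proof of Theorem \ref{T2}}

Let $\sigma:=\frac12(1-|\bar V|)$. Wiener's ergodic theorem, applied to $\int_0^1V\,dt$, shows that
\begin{equation}\label{weak}
V(T\,\cdot,T\,\cdot,\omega)\to\bar V\quad\text{weakly-$*$ in }L^\infty(\R^{d+1})\text{ as }T\to\infty
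\end{equation}
for all $\omega$ in a shift-invariant set $\Omega_0$ of full measure. We only consider such $\omega$. Error terms $o(T)$ refer to the limit $T\to\infty$ with $\omega$ and $\Lambda\ge1$ fixed, and are uniform in the remaining variables. Constants $C$ may change from line to line and do not depend on $T$.

We will need the smoothing estimate
\begin{equation}\label{smooth}
\|Q_{s,t}f\|_\infty\le C_d(t-s)^{-d}\|f\|_1
\end{equation}
for bounded compactly supported $f\ge0$. To see it, let $w(t):=Q_{s,t}f$, so that $w_t+V\cdot\nabla w=\nu\Delta w-c|\nabla w|$. With $d':=\frac d{d-1}$, we have for each $p\ge1$,
\[
\frac d{dt}\int w^p\,dx\le-\int|\nabla w^p|\,dx\le-\|w\|_{pd'}^p .
\]
All these norms are thus non-increasing, and $\|w(t_2)\|_{pd'}\le(t_2-t_1)^{-1/p}\|w(t_1)\|_p$ for $t_1<t_2$. Iterating this with $p=(d')^j$ and time steps $2^{-j-1}(t-s)$, for $j=0,1,\dots$, gives \eqref{smooth} because $\sum_j(d')^{-j}=d$.

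Our first lemma upgrades the volume bound in Theorem \ref{T1} to a pointwise bound in a cone.

\begin{lemma}\label{L3}
For each $\eta\in(0,1)$ there is $R=R(\eta)\ge1$ such that for each $\omega\in\Omega_0$, each $\Lambda\ge1$, and all large $T$, we have
\[
P_{s,t}\chi_{B_R(y)}(x)\ge1-\eta
\]
whenever $s,|y|\in[0,\Lambda T]$, $t-s\in[T/\Lambda,\Lambda T]$, and $|x-y|\le\sigma(t-s)$.
\end{lemma}

\begin{proof}
Let $\lambda:=1-\frac\eta2$, and pick $R\ge\max\{R_0,1\}$ with $e^{-\beta(\ln R)^{1/3}}\le\frac\eta2$. Assume that the claim fails for some $(s_n,t_n,y_n,x_n)$ and $T_n\to\infty$. We can assume that
\[
T_n^{-1}(t_n-s_n,\,x_n-y_n)\to(\theta_*,\xi_*),
\]
where $\theta_*>0$ and $|\xi_*|\le\sigma\theta_*$. The functions
\[
u_n(\theta,\xi):=P_{s_n,s_n+T_n\theta}\chi_{B_R(y_n)}(y_n+T_n\xi)
\]
solve
\[
\partial_\theta u_n+{\rm div}(V_nu_n)=\nu T_n^{-1}\Delta u_n+c_n|\nabla u_n|,
\]
where $(V_n,c_n)$ is the correspondingly shifted and rescaled medium. The rescaled shifts are bounded, so \eqref{weak} gives $V_n\to\bar V$ weakly-$*$.

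By \eqref{BV}, the $u_n$ are bounded in $L^1(0,\Lambda+1;W^{1,1})$. Then the $\partial_\theta u_n$ are bounded in $L^1(0,\Lambda+1;W^{-1,1})$. The Aubin--Lions--Simon lemma \cite[Corollary 4]{Sim} yields a subsequence that converges in $L^1_{\rm loc}$ and almost everywhere to some $U$. Since $c_n|\nabla u_n|+e\cdot\nabla u_n\ge0$ when $|e|\le1$, we obtain
\begin{equation}\label{cone}
\partial_\theta U+(\bar V+e)\cdot\nabla U\ge0\qquad\text{for all }|e|\le1
\end{equation}
in the sense of distributions.

For fixed $\theta>0$ and large $n$, the set $\{u_n(\theta,\cdot)\ge\lambda\}$ lies in $B_{L\theta}$ by \eqref{fs}. By Theorem \ref{T1}, its measure is at least $\kappa_d\theta^d$. So $U$ has Lebesgue points arbitrarily close to $(0,0)$ at which $U\ge\lambda$. By \eqref{cone}, mollifications of $U$ are non-decreasing along lines with velocities in $B_1(\bar V)$. It follows that $U\ge\lambda$ almost everywhere in the open cone $\{|\xi-\theta\bar V|<\theta<\Lambda+1\}$, which contains $(\theta_*,\xi_*)$.

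We can therefore pick $\theta_1<\theta_*$ close to $\theta_*$ such that, with $B:=B_{2L(\theta_*-\theta_1)}(\xi_*)$, the functions $f_n:=(\lambda-u_n(\theta_1,\cdot))_+\chi_B$ tend to $0$ in $L^1$. We have
\[
u_n(\theta_1,\cdot)\ge\lambda-f_n-\chi_{\R^d\setminus B},
\]
and \eqref{sub} gives $P(\lambda-f-g)\ge\lambda-Qf-Pg$. We estimate the last two terms by \eqref{smooth}, which is invariant under our scaling, and by \eqref{fs}. This yields $\liminf_nP_{s_n,t_n}\chi_{B_R(y_n)}(x_n)\ge\lambda$, a contradiction.
\end{proof}

The next lemma plays the role of virtual linearity. It shows that the value of an arbitrary solution at a single point acts as a localized source, with no loss at leading order.

\begin{lemma}\label{L4}
For each $\omega\in\Omega_0$ and $\Lambda\ge1$ we have
\[
P_{0,2t}f(x)\ge P_{0,t}f(y)-o(T),
\]
uniformly in $t\in[T/\Lambda,\Lambda T]$, $|y|\le\Lambda T$, $|x-y|\le\frac\sigma2t$, and Borel $f$ with $|f|\le T+|\cdot|$.
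\end{lemma}

\begin{proof}
By \eqref{sub} and \eqref{tail}, truncating $f$ at the levels $\pm(1+2\Lambda+2L\Lambda)T$ changes both sides by at most $1$. After an affine change of $f$, it thus suffices to take $0\le f\le1$ and any $\eta\in(0,1)$, and to show that $u(t,\cdot):=P_{0,t}f$ satisfies $u(2t,x)\ge u(t,y)-2\eta$ for large $T$.

Let $R:=R(\eta)$ and $Z(s,z):=[s-2,s]\times\overline{B_{2R}(z)}$. By the Harnack inequality, there is $C_R\ge1$ such that nonnegative solutions to $v_t=\nu\Delta v+b\cdot\nabla v$ on $Z(s,z)$ with $|b|\le2M$ satisfy $v(s-1,\cdot)\le C_Rv(s,z)$ on $B_R(z)$. Let $\zeta:=\eta/C_R$.

Start at $(s,z):=(t,y)$. If $Z(s,z)$ contains a point at which $u>u(s,z)+\zeta$, move to that point and repeat. Since $0\le u\le1$, this stops after at most $\zeta^{-1}$ moves. The final point $(s,z)$ is at a distance from $(t,y)$ that is bounded independently of $T$ and $f$, and $u(s,z)\ge u(t,y)$. The Harnack inequality applies to $v:=u(s,z)+\zeta-u$ and gives
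\[
u(s-1,\cdot)\ge(u(t,y)-\eta)_+\,\chi_{B_R(z)} .
\]
For large $T$ we have $|x-z|\le\sigma(2t-s+1)$. So Lemma \ref{L3} yields $u(2t,x)\ge(1-\eta)(u(t,y)-\eta)_+\ge u(t,y)-2\eta$.
\end{proof}

We now define travel times. From here on $P:=P_{0,1}$ and $Q:=Q_{0,1}$, so that $P^n=P_{0,n}$ and $Q^n=Q_{0,n}$ by periodicity in time. Let $\eta_0:=(4+8L/\sigma)^{-1}$ and $R:=R(\eta_0)$. Let $r(y)$ be the smallest positive integer such that
\[
P^n\chi_{B_R(y)}(x)\ge1-\eta_0\qquad\text{whenever }n\ge r(y)\text{ and }|x-y|\le\sigma n .
\]
For any $\delta\in(0,1)$ and $n\ge\delta T$, we can use Lemma \ref{L3} with $(n,\Lambda/\delta)$ in place of $(T,\Lambda)$. This shows that
\begin{equation}\label{r}
\sup_{|y|\le\Lambda T}r(y)=o(T).
\end{equation}
Define
\[
m_y^0:=0,\qquad m_y^{k+1}:=(1+Qm_y^k)\,\chi_{\R^d\setminus B_R(y)},\qquad m_y:=\lim_{k\to\infty}m_y^k,
\]
where the sequence is non-decreasing, and let
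\[
\tau(y,z):=\sup_{x\in B_R(z)}m_y(x).
\]
One may think of $m_y(x)$ as the least expected number of periods that a controlled backward diffusion needs to get from $x$ to $B_R(y)$, although we will not use this. Both $r$ and $\tau$ are measurable in $\omega$ and stationary. That is, $r(y,\Upsilon_x\omega)=r(x+y,\omega)$ and $\tau(y,z,\Upsilon_x\omega)=\tau(x+y,x+z,\omega)$.

We claim that
\begin{equation}\label{mbound}
m_y(x)\le\frac4\sigma\,\phi(x),\qquad\text{where }\phi(x):=|x-y|+r(y).
\end{equation}
Fix $k$ and let $A:=\sup m_y^k/\phi<\infty$. From $m_y^k\le1+Qm_y^k$ we get $m_y^k\le n+Q^nm_y^k$ for all $n$. Given $x$, take $n:=\lceil\phi(x)/\sigma\rceil\le2\phi(x)/\sigma$, so that $Q^n\chi_{\R^d\setminus B_R(y)}(x)\le\eta_0$. Since
\[
m_y^k\le A(\phi(x)+Ln)\,\chi_{\R^d\setminus B_R(y)}+A\,|\cdot-x|\,\chi_{\{|\cdot-x|\ge Ln\}},
\]
\eqref{sub} and \eqref{tail} give
\[
m_y^k(x)\le n+A\Big(\eta_0(\phi(x)+Ln)+\frac14\Big)\le\Big(\frac2\sigma+\frac A2\Big)\phi(x).
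\]
Thus $A\le4/\sigma$, which proves \eqref{mbound}.

Next, $m_y^k\le m_z^k+\tau(y,z)$ for all $k$. This holds on $B_R(z)$ by the definition of $\tau$, and elsewhere it follows by induction because $Q$ preserves order and commutes with constants. Letting $k\to\infty$, we obtain the subadditivity
\begin{equation}\label{subadd}
\tau(y,z')\le\tau(y,z)+\tau(z,z').
\end{equation}
Together with \eqref{r} and \eqref{mbound}, it shows that for points in $B_{\Lambda T}$,
\begin{equation}\label{Lip}
|\tau(y,z)-\tau(y',z')|\le\frac4\sigma\big(|y-y'|+|z-z'|\big)+o(T).
\end{equation}

We also need the equation for $m_y$. Passing to the limit in its definition gives $1+Qm_y=m_y+D$, where $D:=(1+Qm_y)\chi_{B_R(y)}$ satisfies $0\le D\le C\,r(y)\chi_{B_R(y)}$ by \eqref{mbound}. Hence \eqref{sub} yields
\[
0\le n+Q^nm_y-m_y\le\sum_{j=0}^{n-1}P^jD .
\]
When $|x-y|\ge Ln+R$, the sum at $x$ is at most $C\,r(y)\,ne^{-n}$ by \eqref{fs}. So $m_y\le n+Q^nm_y$ everywhere, and
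\begin{equation}\label{meq}
m_y(x)=n+Q^nm_y(x)+o(T)\qquad\text{if }|y|\le\Lambda T,\ n\le\Lambda T,\text{ and }|x-y|\ge Ln+R .
\end{equation}

\begin{lemma}\label{L5}
There is a deterministic, convex, positively $1$-homogeneous $\gamma:\R^d\to[0,\infty)$ with $|x|/L\le\gamma(x)\le4|x|/\sigma$, such that for almost all $\omega$ and each $\Lambda\ge1$,
\begin{equation}\label{mlim}
m_y(x)=\gamma(x-y)+o(T)\qquad\text{for }|x|,|y|\le\Lambda T .
\end{equation}
\end{lemma}

\begin{proof}
Since $r(0)$ need not be integrable, we use an induced transformation. Fix $z\in\bbQ^d$, and $r_0$ such that $E:=\{\omega\in\Omega_0\,|\,r(0,\omega)\le r_0\}$ has positive measure. For almost every $\omega\in E$, let $n_1<n_2<\dots$ be the positive integers $n$ with $\Upsilon_{nz}\omega\in E$. The first return map $\Theta\omega:=\Upsilon_{n_1z}\omega$ preserves $\bbP|_E$, and $\int_En_1\,d\bbP\le1$ by Kac's lemma (for the ergodic theory used here, see \cite{Kre}).

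The functions $X_k:=\tau(0,n_kz)$ satisfy $0\le X_{k+l}\le X_k+X_l\circ\Theta^k$ by \eqref{subadd}, and $X_1$ is integrable on $E$ by \eqref{mbound}. By Kingman's and Birkhoff's theorems, $X_k/k$ and $n_k/k$ have finite limits almost everywhere on $E$, the latter being at least $1$. So $n_{k+1}/n_k\to1$, and \eqref{Lip} shows that $\tau(0,Tz)/T$ converges as $T\to\infty$. Letting $r_0\to\infty$, we see that the limit exists almost surely. It is shift-invariant by \eqref{Lip}, hence almost surely equal to a constant $\gamma(z)$. By \eqref{Lip} again, $\gamma$ extends to a positively $1$-homogeneous function on $\R^d$ with Lipschitz constant $4/\sigma$. Moreover, almost surely $\tau(0,z)=\gamma(z)+o(T)$ for $|z|\le\Lambda T$.

Fix $\eta>0$. For large $j$, the event
\[
E_j:=\{\omega\in\Omega_0\,|\,|\tau(0,z)-\gamma(z)|\le\eta|z|+j\text{ for all }z\in\bbQ^d\}
\]
then has positive probability. By Wiener's ergodic theorem, almost surely each $y\in B_{\Lambda T}$ is within distance $o(T)$ of some $y'$ with $\Upsilon_{y'}\omega\in E_j$. Using \eqref{Lip} and then letting $\eta\to0$ along a sequence, we conclude that almost surely
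\begin{equation}\label{taulim}
\tau(y,z)=\gamma(z-y)+o(T)\qquad\text{for }|y|,|z|\le\Lambda T .
\end{equation}
Now \eqref{subadd} shows that $\gamma$ is subadditive, and so convex. The bound $\gamma(x)\ge|x|/L$ follows from \eqref{meq} and $m_0\ge0$.

Since $m_y(x)\le\tau(y,x)$, it remains to prove the lower bound in \eqref{mlim}. Fix $\delta\in(0,1)$ and let $n:=\lceil\delta T\rceil$. If $|x-y|<Ln+R$, then $\gamma(x-y)\le C(\delta T+1)\le m_y(x)+C(\delta T+1)$. Otherwise we apply Lemma \ref{L4} to $f:=-m_y/C$, which is allowed for large $C$ by \eqref{r} and \eqref{mbound}. Together with \eqref{meq}, it gives for all $x'\in B_R(x)$,
\[
m_y(x')\le2n+Q^{2n}m_y(x')\le2n+Q^nm_y(x)+o(T)=n+m_y(x)+o(T).
\]
Thus $\tau(y,x)\le m_y(x)+\delta T+o(T)$. We conclude by using \eqref{taulim} and letting $\delta\to0$.
\end{proof}

Let $\calS:=\{\gamma<1\}$, which is bounded, open, convex, and contains $0$. Its support function $H$ satisfies $H(q)\le1$ if and only if $q\cdot z\le\gamma(z)$ for all $z$. Fix any $\omega$ for which \eqref{mlim} holds for all $\Lambda$, and let $\ell_q(x):=q\cdot x$. We will show that
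\begin{equation}\label{lin}
Q^n\ell_q(x)=q\cdot x-nH(q)+o(T)\qquad\text{for }|x|,n\le\Lambda T .
\end{equation}
The comparison principle gives
\begin{equation}\label{triv}
|P_{s,t}\ell_q-\ell_q|\le2M|q|(t-s),
\end{equation}
so it suffices to consider $n\ge\delta T$ for an arbitrary fixed $\delta>0$. For such $n$, \eqref{sub} and \eqref{tail} show that two functions which are bounded by $C(T+|\cdot|)$ and ordered on $B_{Ln}(x)$ remain ordered at $x$ after we apply $Q^n$, up to an error $o(T)$. We use this in both directions below. By homogeneity, we can also assume that $H(q)=1$.

For the upper bound, pick $v$ with $q\cdot v=\gamma(v)=1$. Let $y:=x-JTv$, with a constant $J$ so large that $|x-y|\ge Ln+R$. On $B_{Ln}(x)$ we have
\[
\ell_q-q\cdot y\le\gamma(\cdot-y)\le m_y+o(T).
\]
So \eqref{meq} and \eqref{mlim} yield
\[
Q^n\ell_q(x)\le q\cdot y+m_y(x)-n+o(T)=q\cdot y+\gamma(x-y)-n+o(T)=q\cdot x-n+o(T).
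\]

For the lower bound, assume first that $q=\nabla\gamma(v)$ for some point of differentiability $v$ of $\gamma$. Given $\eta>0$, take $J$ so large that $\gamma(Jv+z)\le\gamma(Jv)+q\cdot z+\eta$ for $|z|\le L\Lambda$, and let $y:=x-JTv$. By \eqref{mlim}, on $B_{Ln}(x)$ we have
\[
m_y\le m_y(x)+\ell_q-q\cdot x+\eta T+o(T).
\]
Applying $Q^n$ and using $m_y\le n+Q^nm_y$, and then letting $\eta\to0$, we obtain
\begin{equation}\label{low}
Q^n\ell_q(x)\ge q\cdot x-n-o(T).
\end{equation}
The set of all $q\in\R^d$ for which \eqref{low} holds is convex by \eqref{sub}, and it is closed by \eqref{sub} and \eqref{triv}. So it contains the closed convex hull of the gradients of $\gamma$. Since $\nabla\gamma(v)\cdot v=\gamma(v)$ for almost every $v$, the support function of this hull is at least $\gamma$. The hull therefore contains $\{H\le1\}$, and \eqref{lin} is proved.

Because $P^n(-\ell_q)=-Q^n\ell_q$, this is claim (iii) for integer $t$. For other $t$ we apply $P_{\lfloor t\rfloor,t}$ and use \eqref{fs} and \eqref{triv}, noting that the error in \eqref{lin} is $O(T)$ on all of $\R^d$. Next, rescale the solution from (iii) and pass to the limit as in \eqref{cone}. We get $H(q)\ge(\bar V+e)\cdot q$ for all $q$ and all $|e|\le1$, so $\calS\supseteq B_1(\bar V)$.

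To prove (i), let $u^*$ and $u_*$ be the upper and lower half-relaxed limits of $u^\eps$. By \eqref{fs}, both equal $u_0$ at $t=0$. Let $\varphi$ be smooth, and let $u^*-\varphi$ have a local maximum, equal to $0$, at $(t_0,x_0)$ with $t_0>0$. Put $p:=\nabla\varphi(t_0,x_0)$. Along a sequence $\eps\to0$, pick $(t_\eps,x_\eps)\to(t_0,x_0)$ with $u^\eps(t_\eps,x_\eps)\to u^*(t_0,x_0)$. For small $\theta>0$, pick also $s_\eps\in\eps\Z$ with $s_\eps\to t_0-\theta$. On $B_{2L\theta}(x_0)$ we have
\[
u^\eps(s_\eps,x)\le\varphi(t_0,x_0)-\theta\varphi_t(t_0,x_0)+p\cdot(x-x_0)+C\theta^2+o(1).
\]
By periodicity in time, (iii) applies with the starting time $s_\eps/\eps$. Together with \eqref{tail}, it yields
\[
u^*(t_0,x_0)\le\varphi(t_0,x_0)-\theta\varphi_t(t_0,x_0)+\theta H(-p)+C\theta^2 .
\]
Letting $\theta\to0$ gives $\varphi_t(t_0,x_0)\le H(-p)$. Thus $u^*$ is a viscosity subsolution to $u_t=H(-\nabla u)$, and the same argument with reversed inequalities shows that $u_*$ is a supersolution. The comparison principle and the Hopf--Lax formula for this equation (see \cite{BC}) give $u^*=u_*=\bar u$, which is (i).

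Claim (ii) follows from (i) by comparison. If $x-tv\in G$ for some $v\in\calS$, we use a continuous compactly supported $u_0\le\chi_G$ that equals $1$ near $x-tv$. If $(t,x)$ is not in the closure of $G^\calS$, we use $u_0:=(1-\dist(\cdot,G)/\delta)_+$ with a small $\delta>0$. This finishes the proof of Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}}

It suffices to consider $d=2$, because the flow can then be extended trivially in the other variables. On even scales, the flow will contain motionless fluid in strips that travel at speed $1$, which the flame cannot cross. On odd scales, it will contain discs that carry the flame at speed $1+a$.

Pick $l_k$ $(k\ge1)$ with $l_1$ large, $l_{k+1}\ge l_k^3$, and the numbers $1/l_k$ linearly independent over $\bbQ$. Let
\[
w_k:=l_k^{2/3},\qquad T_k:=l_k^{5/4},\qquad\eps_k:=1/T_k,
\]
so that $l_k/T_k\to0$ and $T_k/w_k^2\to0$. Let $v_k:=1$ for even $k$ and $v_k:=1+a$ for odd $k$. Equip $\Omega:=\prod_k\R^2/l_k\Z^2$ with its Haar measure. For $\omega=(\zeta_k)$, let $X_k(t,x)\in[-\frac{l_k}2,\frac{l_k}2)^2$ be the representative of $x-v_kte_1-\zeta_k$. These fields are stationary under the action $\zeta_k\mapsto\zeta_k-y+v_kse_1$ of $(s,y)\in\R^3$. The action is ergodic, because the independence of the $1/l_k$ means that no nontrivial character of $\Omega$ is invariant.

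Let $D_k:=|X_k\cdot e_1|$ for even $k$ and $D_k:=|X_k|$ for odd $k$. Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Define stream functions by $\psi_0:=0$ and
\[
\psi_k:=\Big(1-\vartheta\Big(\frac{D_k}{2w_k}\Big)\Big)\psi_{k-1}+
\begin{cases}0&\text{if $k$ is even},\\ a\,(X_k\cdot e_2)\,\vartheta(D_k/w_k)&\text{if $k$ is odd},\end{cases}
\]
and let $V_k:=(\partial_2\psi_k,-\partial_1\psi_k)$. At each point at most one of the two terms is nonzero, so $|\psi_k|\le2aw_k$. Derivatives of the cutoff in the first term add at most $Caw_{k-1}/w_k$ to the bounds on the first and second derivatives of $\psi_{k-1}$, and these increments are summable. Hence $\|V_k\|_{C^1}\le Ca$ for all $k$, and we take $a$ so small that $|V_k|\le\frac12$. Also, $\bbE V_k=0$ because $\psi_k$ is bounded and stationary.

For $j>k$, the set $\{D_j\le4w_j\}$ meets $Z_k:=[-l_k^2,l_k^2]\times B_{l_k^2}$ with probability at most $C(l_k^2+w_j)/l_j\le Cl_j^{-1/3}$. By the Borel--Cantelli lemma, almost surely $V:=\lim_jV_j$ exists and equals $V_k$ on $Z_k$ for all large $k$. (We set $V:=0$ where the sequence does not stabilize on compact sets, which is an invariant null event.) This $V$ has the properties listed in the first sentence of the theorem. For large $k$, on $Z_k\cap\{D_k<w_k\}$ we have $V=0$ if $k$ is even and $V=ae_1$ if $k$ is odd.

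Fix a large $k$, write $(l,w,T):=(l_k,w_k,T_k)$, and let $u$ solve \eqref{G} with $u(0,x)=u_0(x_1/T)$. We need to estimate $u(T,x_*)$ at $x_*:=(1+\frac a2)Te_1$. Let $F:\R\to[0,1]$ be smooth and non-increasing, with $F=1$ on $(-\infty,\frac12]$ and $F=0$ on $[1,\infty)$. Below, $C'$ is a large constant depending only on $\nu$ and $F$. When $\nu=0$, solutions are understood in the viscosity sense.

Let $k$ be even. Pick $\xi\in[\frac a4T,\frac a4T+l]$ such that $D_k=0$ on $\{x_1=t+\xi\}$, and let
\[
u^+(t,x):=F\Big(\frac{x_1-t-\xi}w\Big)+\frac{C't}{w^2}.
\]
We have $\partial_tu^+=|\nabla u^+|+C'w^{-2}$, and $V=0$ at those points of $Z_k$ at which $\nabla u^+\ne0$. So $u^+$ is a supersolution in $Z_k$ for $t\ge0$, with $u^+(0,\cdot)\ge u(0,\cdot)$. The supersolution $\sum_{i,\pm}e^{\pm x_i+L_0t-l^2/\sqrt2}$ is at least $1$ on the lateral boundary of $Z_k$. Comparing $u$ with the sum of the two, we get
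\[
u(T,x_*)\le C'Tw^{-2}+4e^{(L_0+2)T-l^2/\sqrt2},
\]
which tends to $0$ as $k\to\infty$.

Let $k$ be odd. Pick $z_0\in B_{3l}$ with $z_0\cdot e_1\le-w$ such that $D_k=0$ along $z(t):=z_0+(1+a)te_1$. Let $t_1:=\frac{1+a/2}{1+a}T$ and
\[
u^-(t,x):=F\Big(\frac{|x-z(\min\{t,t_1\})|-\frac12(t-t_1)_+}w\Big)-\frac{C't}{w^2}.
\]
Then $u^-(0,\cdot)\le u(0,\cdot)$ and $\nu|\Delta u^-|\le C'w^{-2}$. Moreover,
\[
\partial_tu^-+V\cdot\nabla u^-\le|\nabla u^-|-C'w^{-2}.
\]
For $t<t_1$ this holds because $|V-z'|=1$ wherever $\nabla u^-\neq0$, and for $t>t_1$ it holds because $|V|\le\frac12$. So $u^-$ is a subsolution. For large $k$ we have $|x_*-z(t_1)|\le3l\le\frac12(T-t_1)$, and hence
\[
u(T,x_*)\ge u^-(T,x_*)=1-C'Tw^{-2}.
\]
This tends to $1$ as $k\to\infty$, and the proof of Theorem \ref{T3} is complete.

\end{document}
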